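\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\Z}{{\mathbb Z}}\newcommand{\Q}{{\mathbb Q}}\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}\newcommand{\N}{{\mathbb N}}\newcommand{\T}{{\mathbb T}}
\newcommand{\fa}{{\mathfrak a}}\newcommand{\cV}{{\cal V}}\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\mathop{\rm Re}}\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\state}[2]{\par\medskip\noindent{\bf #1.} {\sl #2}\par\medskip}

\begin{document}

\title{Cuspidal exponents in the harmonic analysis of $p$-adic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The aim of this article is to show that the representations of a reductive $p$-adic group which occur in $L^2$ of an algebraic variety have rational cuspidal exponents, with a denominator that does not depend on the variety.

Throughout, $F$ is a finite extension of $\Q_p$, with residue field of cardinality $q$. There is no restriction on $p$. We consider a connected reductive group $G$ over $F$ and a smooth $F$-variety $X$ with an action of $G$. We write $L^2(X)$ for the unitary representation of $G(F)$ on the square integrable half-densities on $X(F)$. The main example is $X=G/H$, where $H$ is any algebraic subgroup; it need not be reductive, spherical or unimodular. The support of $L^2(X)$ is the set of irreducible unitary representations weakly contained in it, and a discrete series of $X$ is an irreducible subrepresentation. An irreducible representation has a cuspidal support $(L,\sigma)$. We denote by $\omega_\sigma$ the central character of $\sigma$, restricted to the maximal split torus $A_L$ of the centre of $L$.

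One expects the support of $L^2(X)$ to consist of representations of Arthur type. For spherical varieties this is part of the conjectures of Sakellaridis and Venkatesh \cite{SV}. For reductive $H$ it is suggested by the method of Burger, Li and Sarnak \cite{BLS}; see \cite{Cl}, and \cite{Ve} for general linear groups. The real part of an Arthur parameter comes from $SL(2,\C)$, so it can only take discrete values. One therefore expects $|\omega_\sigma|$ to be confined to a lattice, the same for all $X$, although it varies continuously in the unitary dual.

For real groups, Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS} proved that the infinitesimal characters of the discrete series of a unimodular real spherical space are real and lie in a lattice depending only on the group. They also expressed the belief that discreteness holds for all algebraic homogeneous spaces. For $p$-adic groups we know only of more restricted results. For $X=G$ symplectic or odd orthogonal, M{\oe}glin \cite[1.5]{Mo} deduced from twisted endoscopy that the cuspidal support of a discrete series is half-integral. The unramified spectrum of many spherical varieties is computed in \cite{Sa}. Finiteness theorems for discrete series are proved for wavefront spherical varieties in \cite[9.2.1]{SV} and for symmetric spaces in \cite{Del}, but they do not locate the exponents.

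We prove that there is an integer $N_G\geq 1$, depending only on the relative root datum of $G$, with the following properties for every $X$.

\medskip
(1) If $(L,\sigma)$ is the cuspidal support of a representation in the support of $L^2(X)$, then $|\omega_\sigma|^{N_G}$ takes its values in $p^{\Z}$.

(2) If this representation is a discrete series of $X$, then in addition $\omega_\sigma/|\omega_\sigma|$ has finite order.
\medskip

These are the theorems of \ref{main} and \ref{discrete}. They give a $p$-adic counterpart of the theorem of \cite{KKOS}, without sphericity, and (1) covers the continuous spectrum as well. The integer $N_G$ is explicit: it is four times the exponent of the Weyl group, multiplied by a lattice index. We do not obtain the exact half-integrality predicted by Arthur parameters, and we do not bound the order in (2).

Here is the method. By a theorem of Denef, the growth of a vector of $L^2(X)$ under Hecke operators is governed by rational powers of $p$. Since this growth is measured by a norm, there is no cancellation between different parts of the spectrum, and the fastest growing exponents are rational. The situation is defined over $\Q(\sqrt p)$, so the Galois conjugates of these exponents must again satisfy the symmetry imposed by unitarity. This bounds their denominators. It also confines them to subvarieties which can be removed by a polynomial in the Hecke operators. An exponent violating (1) would survive this removal, and it can be made to grow by crossing walls at which parabolic induction is irreducible. This use of wall crossing comes from \cite[1.4]{Mo} and \cite[1.1]{KKOS}.

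The last step needs the rationality of cuspidal reducibility points. Sharper results are known for classical groups \cite{Mo}, for most simple groups \cite{So} and for tame groups \cite{Oh}. As we need a statement valid for all groups, we give a proof in section \ref{red}.

\section{Exponents and half-densities}

\subsection{Notation\label{not}}

We identify groups with their $F$-points and fix a uniformizer $\varpi$. Let $e$ be the exponent of the relative Weyl group of $G$, and put $N=4e$.

Fix a Levi subgroup $L$. Let $\Lambda$ be the lattice of cocharacters of $A_L$, embedded in $A_L$ by $x\mapsto x(\varpi)$. Put $\Lambda^*={\rm Hom}(\Lambda,\Z)$, $\fa=\Lambda\otimes\R$ and $W=N_G(L)/L$. We have $w^e=1$ for all $w\in W$. We give $\fa$ the scalar product coming from a rational Weyl invariant scalar product on the cocharacters of a maximal split torus containing $A_L$.

By a root we mean a root of $A_L$ in $G$. For a root $\alpha$, let $\alpha^\vee$ be a generator of the group of elements of $\Lambda$ orthogonal to $\ker\alpha$. Let $L_\alpha$ be the centralizer of the subtorus defined by $\ker\alpha$. Then $L$ is a maximal Levi subgroup of $L_\alpha$, and $\alpha^\vee$ takes values in the derived group of $L_\alpha$.

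Let $\T={\rm Hom}(\Lambda,\C^\times)$ and let $R=\C[\Lambda]$ be its ring of functions; $[x]$ is the monomial attached to $x\in\Lambda$. For $\lambda\in\fa^*$, the element $p^\lambda\in\T$ is $x\mapsto p^{\lambda(x)}$. Every $\nu\in\T$ is written $\nu=p^{\re\nu}u$, with $\re\nu\in\fa^*$ and $u$ unitary. With $\mu_\infty$ the group of roots of unity, put
$$
\Sigma(\nu)=\{\alpha;\ \nu(\alpha^\vee)\in\mu_\infty\, p^{\Z/N}\},\qquad
\fa(\nu)=\bigcap_{\alpha\in\Sigma(\nu)}\ker\alpha\subset\fa .
$$

\subsection{Some reminders on Jacquet modules\label{jac}}

An irreducible representation $\pi$ is said to be of type $L$ if its cuspidal support is of the form $(L,\sigma)$. Let $P=LU$ be a parabolic subgroup, and let $i_P$, $r_P$ be the normalized induction and Jacquet functors. If $\pi$ is of type $L$, the exponents of $\pi$ along $P$ are the generalized eigencharacters of $\Lambda$ in $r_P(\pi)$. They are $W$-conjugates of $\omega_\sigma|_\Lambda$. We use three facts.

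\medskip
(1) If $\pi$ is unitary and $\nu=p^\lambda u$ is an exponent, there is $w\in W$ with $w\lambda=-\lambda$ and $wu=u$. Indeed $\pi$ and its Hermitian dual have the same cuspidal support.

(2) An element $z\in R^W$ acts on $r_P(\pi)$ by the scalar $z(\nu)$, where $\nu$ is any exponent. This scalar is the value at $\pi$ of an element of the Bernstein centre \cite[2.4]{BDK}.

(3) For $K$ compact open, the exponents of the unitary $\pi$ of type $L$ with $\pi^K\neq0$ stay in a compact subset of $\T$. Indeed, by (2), each $z\in R^W$ is bounded on them by the $L^1$-norm of an element of the Hecke algebra, and $R$ is integral over $R^W$.
\medskip

Let $\Lambda^+$ be the set of $x\in\Lambda$ on which the roots in $U$ are $\geq0$, and $R^+=\C[\Lambda^+]$. Every element of $R$ is brought into $R^+$ by multiplication by a monomial. Let $K$ be a compact open subgroup with an Iwahori factorization adapted to $P$ and $\Lambda^+$; there are arbitrarily small ones \cite[1.4.4]{Ca}. Let $\eps_K$ be its Haar measure of mass $1$, and put
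$$T_x=\delta_P(x)^{-1/2}\,\eps_K\,x\,\eps_K\qquad(x\in\Lambda^+).$$
Then $T_xT_y=T_{x+y}$, so we get an algebra homomorphism $f\mapsto T_f$ on $R^+$.

By Bernstein's uniform admissibility \cite{Be}, we can fix $d\geq1$ with $(\dim\pi^K)^2\leq d$ for all irreducible $\pi$. Fix also $b_0\in\Lambda^+$ on which the roots in $U$ are $>0$. By \cite[4.1]{Ca}, the natural map is an isomorphism
$$T_{b_0}^d\,\pi^K\ \simeq\ r_P(\pi)^{K\cap L},\eqno(4)$$
under which $T_x$ becomes the action of $x$.

Finally, let $A$ be an operator of spectral radius $\rho$ on a Hilbert space of dimension $\leq d$. Then, for $n\geq d$,
$$\|A^n\|\leq\sum_{j<d}\binom nj\rho^{\,n-j}(2\|A\|)^j.\eqno(5)$$
To see this, write $A$ in a suitable orthonormal basis as a diagonal matrix plus a strictly upper triangular one, and expand.

\subsection{A lemma on roots\label{roots}}

\state{Lemma}{Let $\lambda\in\frac1N\Lambda^*$, $w\in W$ and $\nu\in\T$ satisfy $w\lambda=-\lambda$ and $(\nu/w\nu)^{2e}=p^{N\lambda}$. Then $w$ fixes $\fa(\nu)$ pointwise. In particular $\lambda$ vanishes on $\fa(\nu)$.}

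Let $S\subset\fa$ be the fixed space of $w$. The centralizer of the corresponding subtorus is a Levi subgroup containing $L$ and a representative of $w$. So $w$ acts trivially on the split centre of this Levi subgroup, which means that $S$ is the intersection of the kernels of the roots vanishing on $S$.

Let $\alpha$ be such a root. The vector $\sum_{j<e}w^j\alpha^\vee$ lies in $S$ and is orthogonal to $S$, so it is $0$. Put $t=\nu p^{-\lambda}$. The hypothesis says that $t^{2e}$ is fixed by $w$, whence $t(\alpha^\vee)^{2e^2}=1$. Thus $\alpha\in\Sigma(\nu)$, and $\fa(\nu)\subset S$.

\subsection{Half-densities and Denef's theorem\label{denef}}

Put $k=\Q(\sqrt p)$. Call elementary a half-density $1_B|\omega|^{1/2}$, where $\omega$ is a nowhere vanishing form of top degree on an affine open subset of $X$, and $B$ is a compact open set of $F$-points of that subset. Let $V_k$ and $V$ be the spans of the elementary half-densities over $k$ and over $\C$. They are smooth representations of $G$, and $V$ is dense in $L^2(X)$. For two elementary vectors,
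$$\langle g\varphi,\varphi'\rangle=\int_{gB\cap B'}|g_*\omega/\omega'|^{1/2}\,|\omega'|.\eqno(1)$$
In particular the scalar product of two elements of $V_k$ lies in $k$.

A function on a subset of $\Z^r$ will be called constructible if its domain is a finite disjoint union of Presburger sets, on each of which it is a finite sum of terms $Q(x)p^{\ell(x)}$. Here $Q$ is a complex polynomial and $\ell$ a rational linear form. Recall that a Presburger set is a Boolean combination of sets defined by rational linear inequalities and congruences.

We use the following theorem, which goes back to Denef \cite{Den}; see \cite[Theorem 3.1.1]{CGH}. Work in the language of valued fields with angular components and constants from $F$. Let $Y_x\subset F^m$ be a definable family of sets indexed by $x\in\Z^r$, and let $\beta$ be a definable integer valued function. Then $x\mapsto\int_{Y_x}q^{-\beta(x,y)}dy$ is constructible, provided that the integrals converge.

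\state{Lemma}{For $\varphi,\varphi'\in V^K$, the function $(x,y)\mapsto\langle T_x\varphi,T_y\varphi'\rangle$ is constructible on $\Lambda^+\times\Lambda^+$.}

Let $A'\subset A_L\cap K$ be a product of groups $1+\varpi^n{\cal O}_F$. Up to the factor $\delta_P(x+y)^{-1/2}$, our function is the mean of $\langle t^{-1}hs\varphi,\varphi'\rangle$ over $h\in K$, $s\in x(\varpi)A'$ and $t\in y(\varpi)A'$. These conditions are definable. Expand $\varphi$ and $\varphi'$ into elementary vectors, insert (1), and use finitely many \'etale charts. Splitting the domain according to the parity of the valuation of $g_*\omega/\omega'$ removes the square root. We obtain a linear combination of integrals of the above kind, which proves the lemma.

\medskip
A Presburger subset of $\N$ is eventually periodic. Hence, for $x,x_0,y_0\in\Lambda^+$ and $n$ large,
$$\langle T_{nx+x_0}\varphi,T_{nx+y_0}\varphi'\rangle=\sum_iQ_i(n)z_i^n,\qquad z_i\in\mu_\infty\,p^{\Q},\eqno(2)$$
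with non-zero polynomials $Q_i$ and distinct $z_i$. Each $|z_i|$ equals $p^{\ell(x,x)}$ for one of the finitely many forms $\ell$ given by the lemma. We call the $z_i$ the roots of the sequence; they are uniquely determined. Recall that such a sequence is $o(r^n)$ if and only if all its roots have modulus $<r$.

\section{Reducibility points of representations induced from cuspidals\label{red}}

\subsection{The statement in corank one\label{corank}}

\state{Proposition}{Let $\sigma$ be an irreducible cuspidal representation of $L$ and $\alpha$ a root. If the representation of $L_\alpha$ induced from $\sigma$ is reducible, then $\omega_\sigma(\alpha^\vee)^2\in p^\Z$.}

Write $\sigma$ as the twist of a unitary $\sigma_u$ by a positive character. By \cite[7.1]{Ca} and \cite[5.4]{Si1}, reducibility forces $N_{L_\alpha}(L)/L$ to have a non-trivial element $w$, with $w\sigma_u\simeq\sigma_u$. As $w\alpha^\vee=-\alpha^\vee$, we get $\omega_{\sigma_u}(\alpha^\vee)=\pm1$. This settles the case $|\omega_\sigma(\alpha^\vee)|=1$.

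Otherwise, by the same references, the induced representation has length $2$ and exactly one of its constituents is essentially square integrable. The restriction of this constituent to the derived group of $L_\alpha$ is a finite sum of discrete series, and $\alpha^\vee$ has the same eigenvalue on their Jacquet modules.

So we may assume that $G$ is semisimple, that $L$ is maximal, and that $\sigma=r_P(\delta)$ for a discrete series $\delta$ of $G$. Let $b$ generate $\Lambda^+$. We show in \ref{rat} that $\omega_\sigma(b)^2$ is a positive rational number, and in \ref{unit} that it is a unit at every prime $\ell\neq p$. This will prove the proposition.

\subsection{Rationality\label{rat}}

Normalize the Haar measure so that compact open subgroups have rational volume. We need two rationality statements.

First, $f(1)\in\Q$ for every idempotent $f$ of the Hecke algebra. Indeed the trace $f\mapsto f(1)$ defines a homomorphism from $K_0$ of the Hecke algebra to $\C$. It is rational on the modules induced from compact open subgroups, and these span $K_0\otimes\Q$ by a theorem of Dat \cite{Da1}; see also \cite{BL}.

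Second, formal degrees are rational. Schneider and Stuhler \cite[III.4]{SS} attach to $\delta$ an Euler--Poincar\'e function $f_\delta$, supported in a finite union of compact subgroups. It satisfies $\tr\pi(f_\delta)=\sum_i(-1)^i\dim{\rm Ext}^i(\delta,\pi)$ for irreducible $\pi$, and $f_\delta(1)$ is the formal degree of $\delta$. By construction, $f_\delta(1)$ is an alternating sum of dimensions divided by volumes.

We now recall Silberger's description of the Plancherel measure (\cite{Si2}; see \cite[section 1]{So}). The classes of unramified twists of $\sigma$ form a family $\sigma_y$, $y\in\C^\times$, with $w\sigma_y\simeq\sigma_{1/y}$ and $\sigma_y$ unitary for $|y|=1$. We have $\omega_{\sigma_y}(b)=\eta y^s$, with $\eta=\pm1$ and $s\geq 1$ an integer. Harish-Chandra's function is
$$\mu(y)=\frac{c\,(1-y^2)^2}{(1-q_1y)(1-y/q_1)(1+q_2y)(1+y/q_2)},\qquad c>0,\ q_1>1,\ q_2\geq1,$$
and $\mu(y)=\mu(1/y)$. The non-unitary reducibility points are the poles of $\mu$. Put $y_1=1/q_1$ and $y_2=-1/q_2$. The discrete series in the Bernstein component are then $\delta_1$ and, if $q_2>1$, $\delta_2$, with $r_P(\delta_i)=\sigma_{y_i}$. Let $D_i$ be their formal degrees, with $D_2=0$ if $q_2=1$.

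After rescaling $c$, the Plancherel formula \cite{Wa} for $f$ in this component reads
$$f(1)=\int_{|y|=1}\tr i_P(\sigma_y)(f)\,\mu(y)\frac{dy}{2\pi iy}+\sum_iD_i\tr\delta_i(f).\eqno(1)$$
The residue of $\mu(y)dy/y$ is $c$ at $0$. At $y_i$ it is $-cr_i$, where
$$r_1=\frac{(q_1^2-1)q_2}{(q_1+q_2)(q_1q_2+1)},\qquad r_2=\frac{(q_2^2-1)q_1}{(q_1+q_2)(q_1q_2+1)}.$$
Note that
$$r_1+r_2=\frac{q_1q_2-1}{q_1q_2+1},\qquad r_1-r_2=\frac{q_1-q_2}{q_1+q_2}.\eqno(2)$$

Choose $K$ with $m=\dim\sigma^{K\cap L}>0$, and let $\eps$ be the central idempotent of the component. Apply (1) to $f=\eps T_b^n$. Since $\eps\eps_K$ has compact support, $f(1)=0$ for $n$ large. By \ref{jac} (4), the traces in (1) are $m\eta^n(y^{sn}+y^{-sn})$ and $m\eta^ny_i^{sn}$. The residue theorem gives
$$\sum_i(D_i-2cr_i)\,y_i^{sn}=0\qquad(n\gg0).$$
Hence $D_1+D_2=2c(r_1+r_2)$. If $q_1\neq q_2$, we even have $D_i=2cr_i$ for each $i$.

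Now apply (1) to the idempotent $f=\eps\eps_K$:
$$f(1)=\dim i_P(\sigma)^K\,\Bigl(c-\frac{D_1+D_2}2\Bigr)+\sum_iD_i\dim\delta_i^K .$$
This shows that $c\in\Q$. So both numbers in (2) are rational, and therefore so are $q_1q_2$ and $q_1/q_2$. Thus $q_i^2\in\Q$. For the index $i$ with $\delta=\delta_i$, the number $\omega_\sigma(b)^2=q_i^{-2s}$ is a positive rational.

\subsection{The primes different from $p$\label{unit}}

The idea of studying reducibility through $\ell$-adic integrality is due to Dat \cite{Da2}. By \cite{BH}, $G$ has a cocompact lattice $\Gamma$, which we may take torsion free. Then $\Gamma$ meets compact subgroups trivially, so the trace of $f_\delta$ on $L^2(\Gamma\backslash G)$ is ${\rm vol}(\Gamma\backslash G)f_\delta(1)\neq0$. Hence some irreducible $\pi\subset C^\infty(\Gamma\backslash G)$ has a non-zero Ext group with $\delta$, and so has the same cuspidal support.

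Identify $\C$ with $\overline\Q_\ell$, where $\ell\neq p$. The functions with values in $\overline\Z_\ell$ provide an admissible lattice in $\pi$. By \cite[Corollary 1.6]{DHKM}, an irreducible $\overline\Q_\ell$-representation is integral if and only if its cuspidal support is integral. So $\omega_\sigma(b)$ is an $\ell$-adic unit, and the proposition of \ref{corank} is proved.

\subsection{Changing the parabolic subgroup\label{walls}}

\state{Corollary}{Let $\pi$ have cuspidal support $(L,\sigma)$, let $\nu=\omega_\sigma|_\Lambda$, and let $a\in\Lambda\cap\fa(\nu)$. There is a parabolic subgroup $P=LU$ such that $a\in\Lambda^+$ and $\nu$ is an exponent of $\pi$ along $P$.}

There is a parabolic subgroup $P_0$ with Levi factor $L$ such that $\pi\hookrightarrow i_{P_0}(\sigma)$. Take a generic point $x$ in the chamber of $P_0$ and follow the half-line $x+ta$, $t\geq0$. It crosses walls one at a time and ends in a chamber whose closure contains $a$. Let $P$ correspond to that chamber.

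A wall $\ker\alpha$ which is crossed satisfies $\alpha(a)\neq0$, so $\alpha\notin\Sigma(\nu)$. By \ref{corank}, the two representations of $L_\alpha$ induced from $\sigma$ are irreducible. They have the same composition factors, so they are isomorphic. Inducing in stages, we get $i_{P_0}(\sigma)\simeq i_P(\sigma)$, and Frobenius reciprocity concludes.

\section{The fastest growing exponents}

In this section $P$ and $K$ are fixed as in \ref{jac}.

\subsection{Growth of a vector\label{growth}}

The group $G$ is of type I, so there is a decomposition
$$L^2(X)=\int^\oplus\pi\otimes M_\pi\,d{\bf m}(\pi).$$
The words ``almost every'' refer to ${\bf m}$, and $\psi_\pi$ denotes the component of a vector $\psi$.

Let $\eps_L$ be the idempotent of the Bernstein centre which selects the representations of type $L$. The element $\eps_L\eps_K$ of the Hecke algebra is fixed by ${\rm Aut}(\C)$, since conjugating a representation does not change its type. So it has rational coefficients. Put
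$$\cV_k=T_{b_0}^d\,\eps_L\eps_KV_k\subset V_k,\qquad \cV=T_{b_0}^d\,\eps_L\eps_KV .$$
These spaces are stable under the $T_x$. For $\psi\in\cV$, the vector $\psi_\pi$ is zero unless $\pi$ is of type $L$. In that case \ref{jac} (4) identifies it with an element of $r_P(\pi)^{K\cap L}\otimes M_\pi$. It generates under $R$ a space of dimension $\leq d$.

We say that $\nu\in\T$ occurs in $\psi_\pi$ if the component of $\psi_\pi$ in the generalized eigenspace of $\nu$ is not zero. For $f\in R^+$ and $m\geq d$,
$$\nu\hbox{ occurs in }(T_f^m\psi)_\pi\iff\nu\hbox{ occurs in }\psi_\pi\hbox{ and }f(\nu)\neq0.\eqno(1)$$

Let $C(\psi)$ be the smallest closed subset of $\fa^*$ which, for almost every $\pi$, contains the real parts of all the $\nu$ occurring in $\psi_\pi$. It is compact by \ref{jac} (3). For $x\in\fa$, put $h_\psi(x)=\max_{\lambda\in C(\psi)}\lambda(x)$, with $h_0=-\infty$.

\state{Lemma}{For $\psi\in\cV$ and $x\in\Lambda^+$, we have $\limsup_n\|T_x^n\psi\|^{1/n}=p^{h_\psi(x)}$.}

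The norm of $T_x$ is bounded independently of $\pi$. So \ref{jac} (5), applied in each fibre, gives the inequality $\leq$.

Conversely, let $r$ be larger than the left side. Then $\sum_nr^{-2n}\|T_x^n\psi\|^2<\infty$. So for almost every $\pi$ the sequence $r^{-n}T_x^n\psi_\pi$ tends to $0$. This forces $|\nu(x)|<r$ for every $\nu$ occurring in $\psi_\pi$, whence $p^{h_\psi(x)}\leq r$.

\subsection{Vertices\label{vertex}}

We call $\lambda\in\Lambda^*\otimes\Q$ a vertex of $\psi$ if there is $b\in\Lambda^+$ such that $h_\psi=\lambda$ on a neighbourhood of $b$ in $\fa$. We then say that $\lambda$ is seen from $b$. Every $\lambda'\in C(\psi)$ is $\leq\lambda$ on that neighbourhood, so there is $c>0$ with
$$\lambda'(b)\leq\lambda(b)-c\,\|\lambda'-\lambda\|\qquad(\lambda'\in C(\psi)).\eqno(1)$$
Since $h_\psi(b)=\lambda(b)$, it follows that $\lambda\in C(\psi)$.

\state{Lemma}{Let $\psi\in\cV$ and $a\in\Lambda^+$ satisfy $h_\psi(a)>0$. Then $\psi$ has a vertex $\lambda$ with $\lambda(a)>0$.}

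By \ref{growth} and \ref{denef} (2), there is a finite set ${\cal E}$ of rational linear forms such that $h_\psi(x)\in\{\ell(x);\ \ell\in{\cal E}\}$ for all $x\in\Lambda^+$. By homogeneity and continuity, the same holds on the closed cone spanned by $\Lambda^+$.

Arbitrarily close to $a$, this cone contains an open ball on which the elements of ${\cal E}$ take pairwise distinct values. On such a ball, $h_\psi$ coincides with a single $\lambda\in{\cal E}$. As ${\cal E}$ is finite and $h_\psi$ is continuous, $\lambda(a)>0$ if the ball is close enough to $a$. We take for $b$ a multiple of a rational point of the ball.

\subsection{Removing a vertex\label{remove}}

For $\lambda\in\fa^*$, consider the Zariski closed set
$$Z_\lambda=\{\nu\in\T;\ \nu/w\nu=p^{2\lambda}\hbox{ for some }w\in W\hbox{ with }w\lambda=-\lambda\}.$$

\state{Lemma}{Let $\lambda$ be a vertex of $\psi\in\cV$, seen from $b$. If $f\in R^+$ vanishes on $Z_\lambda$, then $h_{T_f^m\psi}(b)<\lambda(b)$ for $m=d^2$.}

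The letter $C$ denotes various constants, independent of $\pi$ and $n$. We first check that every $\nu=p^{\lambda'}u$ occurring in some $\psi_\pi$ satisfies
$$|f(\nu)|\leq C\|\lambda'-\lambda\|.\eqno(1)$$
Take $w$ as in \ref{jac} (1), so that $w\lambda'=-\lambda'$ and $wu=u$. If $w\lambda=-\lambda$, then $p^\lambda u\in Z_\lambda$, and (1) follows from the mean value inequality and \ref{jac} (3). If not, then $2\|\lambda'-\lambda\|\geq\|w\lambda+\lambda\|>0$, and (1) holds because $f(\nu)$ is bounded.

Let $A=p^{-\lambda(b)}T_b$ and $B=T_f$, acting on the space generated by $\psi_\pi$. For almost every $\pi$ the spectral radius of $A$ is at most $1$, so $\|A^nB\|\leq Cn^{d-1}$. Since $A$ and $B$ commute, the eigenvalues of $A^nB$ are the numbers $p^{-n\lambda(b)}\nu(b)^nf(\nu)$. By (1) and \ref{vertex} (1), with $t=\|\re\nu-\lambda\|$, their modulus is at most
$$Ct\,p^{-cnt}\leq C/n .$$
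We apply \ref{jac} (5) to the operator $A^nB$:
$$\|(A^nB)^m\|\leq C\max_{j<d}\,n^{-(m-j)+j(d-1)}=Cn^{-d}.$$
Integrating over $\pi$, we find $\|T_{mb}^nT_f^m\psi\|^2=o(p^{2nm\lambda(b)})$. By \ref{denef} (2), all the roots of this sequence have modulus $<p^{2m\lambda(b)}$. The lemma of \ref{growth} gives the result.

\subsection{The denominator of a vertex\label{galois}}

\state{Proposition}{Every vertex $\lambda$ of an element $\psi$ of $\cV_k$ belongs to $\frac1N\Lambda^*$.}

Suppose that $\lambda$ is seen from $b$, and put
$$I=\{f\in R^+;\ h_{T_f\psi}(b)<\lambda(b)\}.$$
By the lemma of \ref{growth}, this is an ideal of $R^+$. It contains no monomial, because $C(T_x\psi)=C(\psi)$. Therefore its set of zeros $Z(I)\subset\T$ is not empty. By \ref{remove}, $Z(I)\subset Z_\lambda$.

Let us show that $I$ is stable under ${\rm Aut}(\C/k)$. For $f=\sum f_x[x]$ and $g=\sum g_y[y]$ in $R^+$, and with $\bar g=\sum\bar g_y[y]$, put
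$$s_n(f,g)=\langle T_b^nT_f\psi,T_b^nT_{\bar g}\psi\rangle=\sum_{x,y}f_xg_y\langle T_{nb+x}\psi,T_{nb+y}\psi\rangle .$$
We have $f\in I$ if and only if, for every $g$, all the roots of $s(f,g)$ have modulus $<p^{2\lambda(b)}$. The condition is necessary by the Cauchy--Schwarz inequality, and it is sufficient by the case $g=\bar f$.

The scalar products on the right lie in $k$. So for $\tau\in{\rm Aut}(\C/k)$ we have $s_n(\tau f,\tau g)=\tau(s_n(f,g))$, and $\tau$ carries the roots of $s(f,g)$ to those of $s(\tau f,\tau g)$. These roots lie in $\mu_\infty p^\Q$, where $\tau$ preserves the modulus. This proves the stability of $I$.

Fix $\nu\in Z(I)$. For every $\tau$ we now have $\tau^{-1}\nu\in Z_\lambda$. That is, there is $w\in W$ with
$$w\lambda=-\lambda,\qquad \nu/w\nu=\tau(p^{2\lambda}).\eqno(1)$$
We may assume $\lambda\neq0$. Write $2\lambda=\frac jm\kappa$, with $\kappa\in\Lambda^*$ primitive and $j,m$ coprime positive integers. For $z\in\C^\times$, let $z^\kappa\in\T$ be $x\mapsto z^{\kappa(x)}$; the map $z\mapsto z^\kappa$ is injective.

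Put $m'=m$ if $m$ is odd and $m'=m/2$ if $m$ is even. Then $p^{1/m}$ has degree $m'$ over $k$, and its $m'$-th power lies in $k$. Hence there is $\tau$ with $\tau(p^{2\lambda})=p^{2\lambda}\zeta^\kappa$, where $\zeta$ is a primitive $m'$-th root of unity.

Let $w_1$ and $w_2$ be given by (1) for the identity and for this $\tau$. Then $w_2\nu=(w_1\nu)\,\zeta^{-\kappa}$, and both $w_i$ send $\kappa$ to $-\kappa$. So $v=w_1^{-1}w_2$ satisfies
$$v\kappa=\kappa,\qquad v\nu=\nu\,\zeta^\kappa .$$
Since $v^e=1$, we get $\zeta^e=1$. Thus $m$ divides $2e$, and $4e\lambda\in\Lambda^*$.

\subsection{Removing all the growing exponents\label{all}}

\state{Proposition}{Let $a\in\Lambda^+$. There is a finite set ${\cal F}\subset\Q[\Lambda^+]$ such that

(i) $h_{T_f^d\psi}(a)\leq0$ for all $f\in{\cal F}$ and all $\psi\in\cV$;

(ii) if $\nu\in\T$ and $a\in\fa(\nu)$, then $f(\nu)\neq0$ for some $f\in{\cal F}$.}

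By \ref{jac} (3), all the sets $C(\psi)$ lie in one compact set $\Omega$. Let $Y$ be the set of $\nu\in\T$ for which there exist $\lambda\in\Omega\cap\frac1N\Lambda^*$ and $w\in W$ with
$$\lambda(a)>0,\qquad w\lambda=-\lambda,\qquad(\nu/w\nu)^{2e}=p^{N\lambda}.$$
There are finitely many such $\lambda$, and $p^{N\lambda}$ has rational values. So $Y$ is the set of common zeros of a finite set ${\cal F}\subset\Q[\Lambda^+]$. It contains $Z_\lambda$ for each of these $\lambda$. If $\nu\in Y$, the lemma of \ref{roots} shows that $a\notin\fa(\nu)$. This is (ii).

By the lemma of \ref{growth}, it suffices to prove (i) for $\psi\in\cV_k$. Then $\psi_1=T_f^d\psi$ also lies in $\cV_k$. Suppose that $h_{\psi_1}(a)>0$. By \ref{vertex}, $\psi_1$ has a vertex $\lambda$ with $\lambda(a)>0$, seen from some $b$. By \ref{galois}, $\lambda\in\Omega\cap\frac1N\Lambda^*$, so $f$ vanishes on $Z_\lambda$. Now \ref{remove} gives $h_{T_f^m\psi_1}(b)<h_{\psi_1}(b)$ for $m=d^2$. But $C(T_f^m\psi_1)=C(\psi_1)$ by \ref{growth} (1). This contradiction proves (i).

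\section{Cuspidal support of the representations in $L^2(X)$}

\subsection{The lattice theorem\label{main}}

For a set $\Sigma$ of roots of $A_L$, the $\alpha^\vee$ with $\alpha\in\Sigma$, together with $\Lambda\cap\bigcap_{\alpha\in\Sigma}\ker\alpha$, generate a subgroup of finite index in $\Lambda$. Let $N_G$ be the product of $N$ with the least common multiple of these indices, over all $L$ and all $\Sigma$.

\state{Theorem}{Let $X$ be a smooth $G$-variety. Let $\pi$ be an irreducible unitary representation with cuspidal support $(L,\sigma)$, and put $\nu=\omega_\sigma|_\Lambda$.

(i) For almost every such $\pi$, the form $\re\nu$ vanishes on $\fa(\nu)$.

(ii) For every such $\pi$ in the support of $L^2(X)$, we have $\re\nu\in\frac1{N_G}\Lambda^*$. In other words, $|\omega_\sigma|^{N_G}$ takes its values in $p^\Z$.}

Fix $P$, $K$ and $a\in\Lambda^+$. Choose a countable subset of $\cV$ with dense span in $\cV$. For almost every $\pi$ of type $L$, each generalized eigencharacter $\nu$ of $r_P(\pi)^{K\cap L}$ occurs in $\psi_\pi$ for some $\psi$ in this subset.

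Suppose that $a\in\fa(\nu)$. By \ref{all} (ii) and \ref{growth} (1), $\nu$ also occurs in $(T_f^d\psi)_\pi$ for some $f\in{\cal F}$. By \ref{all} (i) we get $|\nu(a)|\leq1$, outside a null set of $\pi$.

Now let $P$ and $a$ vary, and let $K$ shrink along a sequence. This involves only countably many null sets. For $\pi$ outside their union and $a\in\Lambda\cap\fa(\nu)$, the corollary of \ref{walls} provides a $P$ to which the above applies. So $|\nu(a)|\leq1$. The same holds for $-a$, which proves (i).

For these $\pi$, the form $\re\nu$ is zero on $\fa(\nu)$ and takes values in $\frac1N\Z$ on the $\alpha^\vee$ with $\alpha\in\Sigma(\nu)$. Hence $\re\nu\in\frac1{N_G}\Lambda^*$. The cuspidal support is a continuous map from the unitary dual to the Bernstein variety \cite{Ta}. So the $\pi$ of type $L$ which violate this condition form an open set of measure zero, and such a set does not meet the support. This proves (ii).

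\subsection{Consequences\label{cons}}

\state{Corollary}{(i) Let $K$ be a compact open subgroup. As $X$ ranges over all smooth $G$-varieties and $\pi$ over the representations in the support of $L^2(X)$ with $\pi^K\neq0$, the real part of the cuspidal support of $\pi$ takes only finitely many values.

(ii) If $\pi$ is in the support of $L^2(X)$ and is the Langlands quotient attached to $(M,\tau,\chi)$, with $\tau$ tempered and $\chi$ a positive character, then $\chi^{N_G}$ takes values in $p^\Z$ on $A_M$. In particular, the Langlands exponents of the non-tempered $\pi$ are bounded away from $0$, independently of $X$.

(iii) Let $\pi$ be a discrete series of $X$ and $G'\subset G$ a connected reductive subgroup. Then assertion (ii) of the theorem holds, with $N_{G'}$, for the support of $\pi|_{G'}$.}

For (i), combine the theorem with \ref{jac} (3). For (ii), we may choose the cuspidal support with $L\subset M$ and $|\omega_\sigma|=\chi$ on $A_M$. For (iii), regard $X$ as a $G'$-variety.

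\section{The case of discrete series\label{discrete}}

\state{Theorem}{Let $\pi_0$ be an irreducible subrepresentation of $L^2(X)$, with cuspidal support $(L,\sigma)$. Then $\omega_\sigma$ is the product of a character of finite order and of a positive character with values in $p^{\Z/N_G}$.}

Put $\nu=\omega_\sigma|_\Lambda=p^{\re\nu}u$. In view of \ref{main}, we have to show that $u$ has finite order. Suppose that it does not. Since $u(\alpha^\vee)$ is a root of unity for $\alpha\in\Sigma(\nu)$, there is $a\in\Lambda\cap\fa(\nu)$ such that $u(a)$ is not a root of unity. As $\pi_0$ is an atom of ${\bf m}$, assertion (i) of \ref{main} applies to it. So $\zeta=\nu(a)=u(a)$ has modulus $1$.

Choose $P$ by \ref{walls}, and $K$ small enough. By \ref{all}, there is $\psi\in\cV$ such that $h_\psi(a)\leq0$ and $\nu$ occurs in $\psi_{\pi_0}$. We first modify $\psi$ so that its orbit under $T_a$ is bounded. We then use the averaging argument of Wiener's lemma.

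\medskip
Let $W_a$ be the stabilizer of $a$ in $W$, and let $w_1=1,\dots,w_s$ represent $W/W_a$. By \ref{roots} with $\lambda=0$, the stabilizer of $\nu$ is contained in $W_a$. So $w_i^{-1}\nu\notin W_a\nu$ for $i\neq1$. We can therefore choose $\theta\in R^{W_a}$ such that, with $\theta_i=w_i\theta$, the function $g=\prod_{j\neq1}(\theta-\theta_j)$ does not vanish at $\nu$.

For $n\geq0$, the polynomial in $\xi$
$$\sum_i\,[nw_ia]\prod_{j\neq i}(\xi-\theta_j)$$
has its coefficients in $R^W$, and its value at $\xi=\theta$ is $[na]g$. Let $\pi$ be of type $L$ and let $\nu_\pi$ be one of its exponents. By \ref{jac} (2), we have the following identity of operators on $r_P(\pi)$:
$$[na]\,g=\sum_i\nu_\pi(w_ia)^n\prod_{j\neq i}\bigl(\theta-\theta_j(\nu_\pi)\bigr).$$
Choose $x$ such that $[x]g$ and the $[x]\theta^j$, for $0\leq j<s$, lie in $R^+$. Put $\psi'=T_{[x]g}\psi$. Then $\nu$ occurs in $\psi'_{\pi_0}$, and the identity gives
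$$T_a^n\psi'_\pi=\sum_{i=1}^st_i^{\,n}v_i,\qquad t_i=\nu_\pi(w_ia),\qquad\|v_i\|\leq C\|\psi_\pi\|.\eqno(1)$$
The vectors $v_i$ do not depend on $n$, and by \ref{jac} (3) the constant $C$ does not depend on $\pi$.

Since $h_\psi(a)\leq0$, the left side of (1) grows at most polynomially in $n$, for almost every $\pi$. So the terms with $|t_i|>1$ cancel each other. It follows that $\|T_a^n\psi'\|$ is bounded.

\medskip
Consider the averages
$$\psi_n=\frac1n\sum_{i<n}\zeta^{-i}T_a^i\psi' .$$
By (1), $\psi'_{\pi_0}$ is a sum of eigenvectors of $T_a$ with eigenvalues of modulus $\leq1$. Its component for the eigenvalue $\zeta$ is not zero, and $(\psi_n)_{\pi_0}$ tends to this component. As $\pi_0$ is an atom,
$$\liminf_n\|\psi_n\|>0.\eqno(2)$$

On the other hand, $\Phi(i,j)=\langle T_a^i\psi',T_a^j\psi'\rangle$ is bounded, and it is constructible on $\N^2$ by \ref{denef}. Let $D$ be a common modulus for the congruences in its description. For fixed $j$, the inequalities in this description cut $\N$ into a bounded number of intervals. On the intersection of such an interval with a class modulo $D$, the function $\Phi(\cdot,j)$ is a sum of terms $Q(i)p^{\gamma i}$. The rational numbers $\gamma$ belong to a finite set and the degrees are less than some $m$, both independent of $j$.

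Put $\Delta(\xi)=\prod_\gamma(\xi^D-p^{\gamma D})^m$, and let $S$ be the shift $i\mapsto i+1$. Then $\Delta(S)\Phi(\cdot,j)$ vanishes outside a set whose cardinality is bounded independently of $j$. Since $\Phi$ is bounded, we obtain
$$\Delta(\zeta)\sum_{i<n}\zeta^{-i}\Phi(i,j)=\sum_{i<n}\zeta^{-i}\bigl(\Delta(S)\Phi\bigr)(i,j)+O(1)=O(1),$$
uniformly in $n$ and $j$. Now $\Delta(\zeta)\neq0$, because $\zeta$ has modulus $1$ and is not a root of unity. Therefore
$$\|\psi_n\|^2=\frac1{n^2}\sum_{j<n}\zeta^{j}\sum_{i<n}\zeta^{-i}\Phi(i,j)=O(1/n).$$
This contradicts (2), and the theorem is proved.

\bigskip
Let us end with what has not been done. The argument of \ref{galois} uses only the field generated by an exponent. For this reason it produces powers of $p$ rather than of $q$, and it loses the factor $e$. Reaching the exact half-integrality predicted by Arthur parameters seems to require more of the geometry of $X$ than the lemma of \ref{denef}. The same is true of a bound, independent of $X$, for the order of the finite order character in the last theorem.

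\end{document}
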